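\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\A{{\mathbb A}}\def\F{{\mathbb F}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}\def\T{{\mathbb T}}
\def\cO{{\mathcal O}}\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}\def\cS{{\mathcal S}}\def\cW{{\mathcal W}}
\def\fc{{\mathfrak c}}\def\eps{\varepsilon}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\MC}{MC}\DeclareMathOperator{\rk}{rk}
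\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Non-selfdual automorphic representations]
{Non-selfdual cohomological automorphic representations of $\GL(n)$ over $\Q$
with full monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R39; Secondary 11F80, 11F75}
\keywords{Galois representations, automorphy lifting, middle convolution}

\begin{abstract}
For every $n\geq 3$, we construct infinitely many twist classes of cuspidal
automorphic representations of $\GL_n(\A_\Q)$ which are cohomological with
trivial coefficients and whose Galois representations have Zariski dense image
in $\GL_n$. They satisfy the Ramanujan--Petersson conjecture at every prime.
To obtain them, we construct a one-parameter family of non-selfdual compatible
systems of rank $n$ over $\Q$, and show that a positive proportion of its
members are automorphic over $\Q$. The proof uses a chain of six congruences
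and two automorphy lifting theorems. The first concerns polarized
representations and has no hypothesis on the residual image. The second needs
no polarization and allows primes smaller than $n$.
\end{abstract}

\maketitle

\section{Introduction}

Most known cuspidal cohomology classes of congruence subgroups of $\SL_n(\Z)$,
for $n\ge3$, come from smaller groups. They are selfdual up to twist, or
induced, or tensor products. The purpose of this paper is to show that, for
every $n\geq3$, there are infinitely many classes with no such origin. Their
Galois representations have Zariski dense image in $\GL_n$.

As far as we know, the literature contains no example over $\Q$ with $n\geq4$,
and only finitely many twist classes, all found by computer, with $n=3$.

\subsection{Earlier results}

Ash--Grayson--Green \cite{AGG} found the first non-selfdual classes for
$\SL_3(\Z)$. Van Geemen--Top \cite{vGT} constructed a family of non-selfdual
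motives of rank three, and matched one of them experimentally with a class of
level $128$. Ito--Koshikawa--Mieda \cite{IKM} proved this match, deduced the
Ramanujan--Petersson conjecture for the class, and asked about other
non-selfdual motives. Their method needs the automorphic representation to be
computed first. Miagkov \cite{Mia} proved that the van Geemen--Top family is
potentially automorphic, and Qian \cite{Qia} proved a potential automorphy
theorem in every rank. These results do not produce automorphic representations
over $\Q$.

In higher rank, Scholten \cite{Scholten} gave a conditional construction of
non-selfdual regular Galois representations of dimension four.
Ramakrishnan--Wang \cite{RW} constructed non-selfdual cuspidal classes by
automorphic induction and by the product $\GL(2)\times\GL(3)$.

\subsection{The main results}

Fix an isomorphism $\iota_\ell\colon\overline\Q_\ell\cong\C$ for each prime
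$\ell$. Let $F$ be a totally real or CM field, with absolute Galois group
$G_F$. A cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ has
\emph{weight zero} if $\pi_\infty$ has the infinitesimal character of the
trivial representation. We write $\rho_{\pi,\ell}$ for the $\ell$-adic
representation attached to it in \cite{HLTT}, \cite{Scholze}.

\begin{thm}\label{Main}
Let $n\geq3$. Let $F_0$ be $\Q$, or more generally any totally real or CM
field, and let $S$ be a finite set of finite places of $F_0$. There are
infinitely many cuspidal automorphic representations $\pi$ of
$\GL_n(\A_{F_0})$ of weight zero, no two of which are twists of each other,
with the following properties.
\begin{enumerate}
\item For every $\ell$, the image of $\rho_{\pi,\ell}$ is Zariski dense in
$\GL_n$.
\item $\pi_v$ is tempered for every finite place $v$.
\item $\pi_v$ is a twist of the Steinberg representation for every $v\in S$.
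\end{enumerate}
\end{thm}

These representations come from an explicit family. Put
\[ X=\Spec\Q\bigl[x,1/(x^3+3x)\bigr]. \]
In Section \ref{Sec:Family} we construct a compatible system of lisse sheaves
of rank $n$ on $X$, of geometric origin, whose geometric monodromy group
contains $\SL_n$. Let
$\rho_{x,\ell}\colon G_\Q\to\GL_n(\overline\Q_\ell)$ be its fibre at
$x\in X(\Q)$.

\begin{thm}\label{Family}
There are a finite set of primes $S_0$ and a non-empty open subset
$\mathcal U\subset\prod_{p\in S_0}\Q_p$, depending only on $n$, with the
following property. Let $F_0$ be a totally real or CM field. For every
$x\in X(\Q)\cap\mathcal U$ outside a thin set, there is a cuspidal automorphic
representation $\pi_x$ of $\GL_n(\A_{F_0})$ of weight zero such that
\[ \rho_{\pi_x,\ell}\cong\rho_{x,\ell}|_{G_{F_0}}\qquad\text{for every }\ell. \]
It satisfies (1) and (2) of Theorem \ref{Main}. Its component at $v$ is a twist
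of the Steinberg representation if and only if $v(x)<0$.
\end{thm}

The following two consequences are immediate. The first uses the fact that thin
sets have density zero. The second uses the Jacquet--Langlands correspondence
\cite{Bad}.

\begin{cor}
For a positive proportion of $x\in\Q$, ordered by height, the $L$-function of
$\{\rho_{x,\ell}\}_\ell$, with the factors of $\pi_x$ at the bad places, is
entire and satisfies a functional equation.
\end{cor}

\begin{cor}
Let $\mathcal D$ be a central simple algebra of degree $n\geq3$ over $\Q$ which
splits over $\R$. The complex cohomology of the congruence subgroups of
$\SL_1(\mathcal D)$ contains infinitely many twist classes of systems of Hecke
eigenvalues whose Galois representations have Zariski dense image in $\GL_n$.
\end{cor}

\begin{rem}
We do not prove that every fibre of the family is automorphic. We also say
nothing about the existence of such representations in non-zero weight.
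\end{rem}

\subsection{Outline of the proof}

We start from rigid local systems of rank $n-1$ in Simpson's even and odd
families \cite{Sim}. We pull them back by a double cover, twist by a character,
and apply one middle convolution. The resulting local systems
$W(\alpha,\beta,\chi)$ depend on three roots of unity. Their monodromy at the
rational point $\infty$ has a single Jordan block. This makes their
Hodge--Tate weights distinct, and makes a fibre ordinary at $\ell$ when $x$ is
suitably $\ell$-adically close to $\infty$.

One member is non-selfdual and descends to $\Q$. The members with $\alpha=1$
are conjugate selfdual. We join the non-selfdual member to a symmetric power of
an elliptic curve by congruences modulo
\[ 2,\quad 3,\quad 2,\quad q,\quad 3,\quad q, \]
starting from the elliptic curve. Here $q$ is a large auxiliary prime.

The first four congruences are between polarized representations, but the
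residual representations may be reducible or even trivial. We cross them by
Theorem \ref{ThmP}. After a solvable base change, we join two congruent
representations by a family over $(\cO/\varpi^N)[[T]]$, ramified at a number of
Taylor--Wiles places which is bounded independently of $N$. The vanishing of
the adjoint Selmer group at the automorphic end, due to Newton--Thorne
\cite{NT}, lets us carry an eigenform along the family.

The last two congruences involve representations with no polarization. The
theorems of \cite{ACC}, \cite{MT} require $\ell>n$ and $\zeta_\ell\notin F$, so
they do not apply. Theorem \ref{ThmN} removes both conditions in our situation.

\begin{rem}
Several ingredients are borrowed. Chains of congruences between rigid local
systems go back to Darmon \cite{Dar}. Middle convolution was used to construct
families with large monodromy over $\Q$ by Dettweiler and Reiter \cite{DR},
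\cite{Det}. Our construction of families is modelled on the relative lifting
method of Fakhruddin--Khare--Patrikis \cite{FKP}. Taylor--Wiles places whose
Frobenius eigenvalues are distinct only in characteristic zero are used in
\cite{Pan}, \cite{NT}, and our Fitting ideal argument is the one behind Wiles'
congruence ideal. Theorem \ref{ThmN} adapts \cite{ACC}, using the count of
\cite{Tho17} for fields containing $\zeta_\ell$. For related lifting theorems
in rank two, see \cite{AKT}, \cite{DT}.
\end{rem}

\subsection{Outline of this paper}

Section \ref{Sec:Prelim} describes the local conditions we use. Section
\ref{Sec:Family} constructs the local systems. Sections \ref{Sec:P} and
\ref{Sec:N} contain the two lifting theorems; they do not depend on Section
\ref{Sec:Family}. The main theorems are proved in Section \ref{Sec:Proof}.

\section{$\ell$-adic representations of Steinberg type}\label{Sec:Prelim}

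\subsection{Notation}

Let $E/\Q_\ell$ be a sufficiently large finite extension, with ring of integers
$\cO$, uniformizer $\varpi$ and residue field $k$. The cyclotomic character
$\eps$ has Hodge--Tate weight $-1$. We write $\cN$ for the monodromy operator
of a Weil--Deligne representation, and $\mathrm Nv$ for the norm of a place.

We call a representation of $G_F$ \emph{automorphic} if it is isomorphic to
$\rho_{\pi,\ell}$ with $\pi$ cuspidal of weight zero. By Varma \cite{Var}, for
$v\nmid\ell$ the Weil--Deligne representation of $\rho_{\pi,\ell}$ at $v$ has
the same semisimplification as
$\iota_\ell^{-1}\mathrm{rec}(\pi_v\otimes|\det|^{(1-n)/2})$.

Automorphy is unaffected by a solvable extension of totally real or CM fields
over which the representation remains irreducible
\cite[Proposition 6.5.13]{ACC}. Such extensions exist with prescribed
completions at finitely many places, linearly disjoint from a given finite
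extension \cite[Lemma 4.1.2]{CHT}.

Let $K/\Q_\ell$ be finite. Consider the identity
\begin{equation}\label{Ord}
(\rho(\sigma_1)-1)(\rho(\sigma_2)-\eps^{-1}(\sigma_2))\cdots
(\rho(\sigma_n)-\eps^{1-n}(\sigma_n))=0\qquad(\sigma_i\in I_K).
\end{equation}
If an $\ell$-adic representation of $G_K$ satisfies it, the spans of the images
of the partial products form a $G_K$-stable filtration. Inertia acts on the
graded pieces by $1,\eps^{-1},\dots,\eps^{1-n}$. Hence the representation is
semistable \cite{PR}.

\subsection{Representations of type $\Sigma$}

\begin{defn}
An $n$-dimensional $\ell$-adic representation of the Galois group of a
$p$-adic field (possibly with $p=\ell$) is \emph{Steinberg} if it is conjugate
to an upper triangular representation with diagonal
$1,\eps^{-1},\dots,\eps^{1-n}$, and $\cN^{n-1}\neq0$.

Let $\Sigma$ be a finite set of finite places of $F$, containing the places
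above $\ell$ and at least one other place. A finitely ramified representation
$\rho\colon G_F\to\GL_n(\overline\Q_\ell)$ has \emph{type $\Sigma$} if it is
potentially Steinberg at each $v\in\Sigma$, and potentially unramified and pure
of weight $n-1$ at each finite $v\notin\Sigma$.
\end{defn}

\begin{lem}\label{Basic}
\begin{enumerate}
\item Suppose $\rho$ is finitely ramified, de Rham above $\ell$, pure of weight
$n-1$ at almost all places, and potentially Steinberg at some $v\nmid\ell$.
Then $\rho$ is irreducible on every open subgroup.
\item Suppose $\rho_{\pi,\ell}$ has type $\Sigma$. Then $\pi_v$ is tempered,
and not a twist of the Steinberg representation, for $v\notin\Sigma$. It is a
twist of the Steinberg representation by a character of finite order for
$v\in\Sigma$, $v\nmid\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A subrepresentation of dimension $j>0$ equals $\ker\cN^j$ at $v$. Its
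determinant comes from an algebraic Hecke character, which has weight $j(j-1)$
at $v$ and weight $j(n-1)$ at almost all places. So $j=n$.

(2) Varma's theorem determines the cuspidal support of $\pi_v$, and there is
only one generic representation with a given cuspidal support.
\end{proof}

\subsection{Local families}

\begin{lem}\label{LocalPath}
Let $K/\Q_p$ be finite, and let $\rho_0,\rho_1\colon G_K\to\GL_n(\cO)$ be
Steinberg. There is a continuous homomorphism $s\colon G_K\to\GL_n(E[T])$, with
entries of bounded degree, which specializes to $\rho_0$ at $T=0$ and to
$\rho_1$ at $T=\varpi$, and which is conjugate to an upper triangular
homomorphism with diagonal $1,\dots,\eps^{1-n}$. For each $M$, it maps an open
subgroup of $G_K$ into $1+\varpi^MM_n(\cO[T])$.
\end{lem}

\begin{proof}
Since $\SL_n(E)$ is generated by elementary matrices, any two of its elements
are the values at $0$ and $\varpi$ of an element of $\SL_n(E[T])$. So we may
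assume that $\rho_0,\rho_1$ are upper triangular. Interpolate the cocycles on
the first superdiagonal linearly. The obstruction to interpolating an entry on
the $j$-th superdiagonal lies in $H^2(G_K,E(j))\otimes T(T-\varpi)E[T]$, which
is zero for $j\geq2$. The last assertion follows from continuity.
\end{proof}

\section{Non-selfdual local systems of rank $n$}\label{Sec:Family}

Put $d=n-1$ and $m=\lfloor d/2\rfloor$. Let $\omega$ be a primitive cube root
of unity.

\subsection{Simpson's local systems}

We need a model which makes sense over any ring $R$. Let
$\alpha,\beta\in R^\times$. On the free module $\mathbf M$ with basis
$e_1,e_2,\dots$, define operators by
\begin{gather*}
T_0e_1=-e_1,\qquad T_0e_{2i}=e_{2i+1},\qquad T_0e_{2i+1}=e_{2i},\\
T_1e_{2i-1}=e_{2i},\qquad T_1e_{2i}=(\alpha+\beta)e_{2i}-\alpha\beta e_{2i-1}.
\end{gather*}
Then $T_0^2=1$ and $(T_1-\alpha)(T_1-\beta)=0$. Put $u=T_0T_1$. We have
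$u^ie_1=e_{2i+1}$, and $u^{-i}e_1$ is a unit multiple of $e_{2i}$ plus earlier
basis vectors. So $M_j=\langle e_1,\dots,e_j\rangle$ has a basis consisting of
$j$ consecutive vectors $u^ie_1$. In particular
$M_d\cong\mathbf M/(u-1)^d\mathbf M$. Through this isomorphism, $u$ acts on
$M_d$ as a regular unipotent operator $U$.

If $d$ is odd, put $g_0=T_0|_{M_d}$. If $d$ is even, put $g_1=T_1|_{M_d}$. In
each case define the other operator by $g_0g_1=U$. This other operator $g_i$
preserves $M_{d-1}$ and agrees with $T_i$ there. Since $\det U=1$, it acts on
$M_d/M_{d-1}$ by
\[ \gamma=\pm(\alpha\beta)^{-m}. \]
Let $\cS(\alpha,\beta)$ be the local system on $\A^1\setminus\{0,1\}$ with
monodromy $g_0,g_1,U^{-1}$ at $0,1,\infty$. Let $V(\alpha,\beta)$ be its
pullback to $X(\C)$ by $x\mapsto-x^2/3$. The monodromy of $V(\alpha,\beta)$ at
$0,\pm\sqrt{-3},\infty$ is conjugate to $g_0^2,g_1,U^{-2}$.

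\begin{lem}\label{Irred}
Let $R$ be a field of characteristic different from $2$. If
$-1\notin\{\alpha,\beta,\alpha\beta\}$, then $\cS(\alpha,\beta)$ and
$V(\alpha,\beta)$ are absolutely irreducible.
\end{lem}

\begin{proof}
We may assume $R$ is algebraically closed. An irreducible quotient of $M_d$ of
dimension $j<d$ must be $M_d/(U-1)^jM_d$. The subspace $M_{d-1}$ maps onto it,
so both quadratic relations hold on it. An irreducible module for two operators
satisfying quadratic relations has dimension at most $2$. If $j=1$, then
$g_0=-1$ and $U=1$, so $-1\in\{\alpha,\beta\}$. If $j=2$, neither operator is
scalar, so $1=\det U=-\alpha\beta$. Both cases are excluded.

By Clifford's theorem $V(\alpha,\beta)$ is semisimple. It is indecomposable
because $U^2$ has a single Jordan block.
\end{proof}

We shall use Scott's inequality \cite{Sco}. For the local monodromies $A_i$ of
a non-trivial irreducible local system of rank $d$, including the one at
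$\infty$, it says that $\sum\rk(A_i-1)\geq2d$.

\subsection{Middle convolution}

We recall the construction of \cite{Kat96} in the form given in \cite{DR},
\cite{DR07}. Let $V$ be an absolutely irreducible local system of rank $>1$
over a field, with monodromies $A_1,A_2,A_3$ at the finite singular points.
Assume $A_1A_2A_3$ is unipotent, and let $\chi\neq0,1$.

There is a local system $C_\chi(V)$ on the space $V^3$. Its matrices are
universal polynomials in $\chi$ and the $A_i$. The subspace $\ker(A_i-1)$ of
the $i$-th summand is invariant. The $i$-th generator acts on it by $\chi$, and
the others act trivially. Under our assumptions,
\begin{equation}\label{MCdef}
\MC_\chi(V)=C_\chi(V)\Big/\bigoplus\nolimits_i\ker(A_i-1).
\end{equation}
It is absolutely irreducible, and $\MC_{\chi^{-1}}\MC_\chi(V)\cong V$. Over
$\C$ it agrees with Katz's cohomological construction, and
$\MC_\chi(V)^\vee\cong\MC_{\chi^{-1}}(V^\vee)$.

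Write $J(\mu,j)$ for a Jordan block. By \cite[Lemma 4.1]{DR}, at a finite
point a block $J(\mu,j)$ with $\mu\neq1,\chi^{-1}$ becomes $J(\mu\chi,j)$, a
block $J(1,j)$ becomes $J(\chi,j-1)$, and the remaining new blocks are
$J(1,1)$. At $\infty$, a block $J(1,j)$ becomes $J(\chi^{-1},j+1)$.

Let $q>3$ be a prime, to be chosen below. A triple $\tau=(\alpha,\beta,\chi)$
of complex roots of unity is \emph{admissible} if $\chi\in\{-1,-\zeta_q\}$ and
either
\begin{itemize}
\item $(\alpha,\beta)=(\omega,\omega^2)$, or
\item $\alpha=1$, and $\beta$ has order $2^a3^b>4n$ for some $a,b\ge0$.
\end{itemize}
Let $L_\alpha$ be the local system of rank one with monodromy $\alpha^{\mp1}$
at $\pm\sqrt{-3}$, unramified elsewhere. We define
\[ W(\tau)=\MC_\chi\bigl(V(\alpha,\beta)\otimes L_\alpha\bigr). \]

\begin{prop}\label{Geom}
Let $\tau$ be admissible.
\begin{enumerate}
\item $\cS(\alpha,\beta)$ is rigid, so it is determined by the conjugacy
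classes of its local monodromies.
\item $W(\tau)$ is irreducible of rank $n$. Its monodromy has finite order at
each finite point, and is a single Jordan block at $\infty$.
\item The semisimplified reduction of $W(\tau)$ modulo $\ell$ depends only on
the reduction of $\tau$. It is trivial if $\ell=2$ and $\tau$ reduces to
$(1,1,1)$.
\item The Zariski closure of the monodromy group of $W(\omega,\omega^2,-1)$
contains $\SL_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_0,A_\pm$ be the monodromies of $V(\alpha,\beta)\otimes L_\alpha$. If $d$
is odd, then $A_0=1$, and $g_1$ is semisimple with distinct eigenvalues
$\alpha,\beta,\gamma$ of multiplicities $m,m,1$. If $d$ is even, then $g_1$ is
semisimple with multiplicities $m,m$, and $A_0=g_0^2$ is trivial on $M_{d-1}$.
In both cases $\dim\ker(A_\pm-1)=m$. For $d$ even, Scott's inequality gives
$\rk(A_0-1)=1$. Thus in both cases
\[ \rk(A_0-1)+\rk(A_+-1)+\rk(A_--1)=n. \]

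(1) The centralizers of $g_0,g_1,U$ have dimensions $(m+1)^2+m^2$, $2m^2+1$,
$d$ if $d$ is odd, and $m^2+(m-1)^2+1$, $2m^2$, $d$ if $d$ is even. The sum is
$d^2+2$, which is Katz's criterion \cite[Theorem 1.1.2]{Kat96}.

(2) By admissibility, $\chi^{-1}$ is not an eigenvalue of $A_0$ or $A_\pm$.
These matrices are semisimple, except that $A_0$ may be a transvection. Apply
the rules above.

(3) The dimensions of the kernels in \eqref{MCdef} do not depend on $\tau$.
This gives the first assertion. In characteristic $2$ with $\alpha=\beta=1$,
the involutions $T_0,T_1$ preserve $(u-1)^d\mathbf M$. So $g_0,g_1$ generate a
dihedral $2$-group, and all constituents of $V(1,1)$ are trivial. The functor
$C_1$ is exact and takes trivial local systems to trivial ones.

(4) Write $W,V,L$ for the local systems concerned. The derived group of the
identity component contains a regular unipotent element. By
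\cite[11.6]{Kat88}, it is $\SL_n$ or it acts irreducibly preserving a bilinear
form. In the second case $W^\vee\cong W\otimes L'$ with $L'$ of rank one. At
each finite point, the eigenvalue $1$ of $W$ has strictly larger multiplicity
than any other. So $L'$ is trivial. Applying $\MC_{-1}$, we find that
$V\otimes L$ is selfdual. But $V$ is selfdual by (1), so
$V\cong V\otimes L^2$. Then $V$ is a non-trivial direct sum on a subgroup of
index three. This is impossible, since that subgroup contains a regular
unipotent element.
\end{proof}

\subsection{Residual monodromy}

We call a finite subgroup $H\subset\GL_n(\overline\F_\ell)$ \emph{large} if it
has no quotient of order $\ell$, if $H^1(H,M_n(\overline\F_\ell))=0$, and if
its elements with $n$ distinct eigenvalues span $M_n(\overline\F_\ell)$.

\begin{prop}\label{Large}
Let $q\equiv11\pmod{12}$ be sufficiently large. Let $(\tau,\ell)$ be
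$((\omega,\omega^2,-1),q)$ or $((\omega,\omega^2,-\zeta_q),3)$. Let $H_0$ be
the monodromy group of $W(\tau)$ modulo $\ell$.
\begin{enumerate}
\item Every finite subgroup of $\GL_n(\overline\F_\ell)$ containing $H_0$ as a
normal subgroup is large.
\item There is an element of $\pi_1(X(\C))$ which has $n$ distinct eigenvalues
on $W(\tau)$ modulo $\ell$, for all choices of $\zeta_q$ simultaneously.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\ell=q$. By Proposition \ref{Geom} (4), finitely many monodromy elements
with distinct eigenvalues span $M_n(\C)$. These properties persist modulo large
$q$. The other two conditions hold for every irreducible group when
$\ell\geq2(n+1)$, by the appendix of \cite{Tho12}.

Let $\ell=3$. Put $\overline V=V(1,1)$ over $\F_3$. It is absolutely
irreducible by Lemma \ref{Irred}. If $d$ is even, then $g_1\sim J(1,2)^m$, and
Scott's inequality shows that $g_0^2$ is a transvection. If $d$ is odd, it
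shows that $\rk(g_1-1)=m+1$. Then $g_1$ is conjugate to
$J(1,2)^m\oplus J(-1,1)$ or to $J(1,2)^{m-1}\oplus J(1,3)$. So
$\MC_t(\overline V)$ is a local system of rank $n$ over $\F_3[t^{\pm1}]$. Its
specialization at $t=-\zeta_q$ is the reduction of $W(\tau)$.

Let $G$ be the Zariski closure of its monodromy group over
$\overline{\F_3(t)}$. We claim that $G\supset\SL_n$.

If $n$ is odd, the generators are semisimple with eigenvalues $1$ and $t$. So
$G$ is connected, and it contains a pseudo-reflection $B$ with eigenvalue $t$.

If $n$ is even, there are two non-trivial generators. Each is conjugate to
$B=\mathrm{diag}(1_{m+1},th)$, where $h\in\GL_{m+1}$ is a reflection or a
transvection. So $G^\circ$ is not scalar, and $G$ is generated by $G^\circ$ and
two pseudo-reflections. A pseudo-reflection permutes the isotypic components of
$G^\circ$ trivially, unless it interchanges just two of them and they are
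lines. Two transpositions cannot act transitively on $n\geq4$ lines. Hence the
action of $G^\circ$ is isotypic. A pseudo-reflection is not a tensor product of
two matrices of size at least $2$, so $G^\circ$ is irreducible.

In both cases, the derived group of $G^\circ$ is irreducible and is normalized
by a pseudo-reflection. In odd characteristic such a group is $\SL_n$,
$\mathrm{Sp}_n$ or $\mathrm{SO}_n$. This follows by applying the classification
of finite primitive groups generated by pseudo-reflections (Wagner,
Zalesski\u\i--Sere\v zkin; see \cite[Section 1]{KM}) to its points over large
finite fields. The matrix $B$ is not conjugate to a scalar multiple of
$B^{-1}$. So it is not a similitude, and the claim follows.

The claim gives (2) and the spanning condition for large $q$, since these
exclude only finitely many values of $t$.

By \cite[Theorem 0.5]{LP}, there is a representation of $\mathrm{PGL}_n$ with
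the following property. If a finite subgroup has the same invariant subspaces
in it as $\mathrm{PGL}_n$, then it lies between the fixed group of a Frobenius
map and the derived group of that fixed group. The hypothesis is a
constructible condition on $t$, and it holds at the generic point. So for large
$q$ the group $[H_0,H_0]$ is conjugate to $\SL_n(k')$ or $\mathrm{SU}_n(k')$
for a finite field $k'$.

Since $q\equiv11\pmod{12}$, the field $\F_3(\zeta_q)$ has odd degree. The
traces of $\mathrm{SU}_n(k')$ generate a field of even degree, so this case
does not occur. Also $\#k'\to\infty$ with $q$, because the projective image of
$H_0$ has order divisible by $q$.

A group $H$ as in (1) lies in $\overline\F_3^\times\GL_n(k')$. So it contains
the perfect group $\SL_n(k')$ with index prime to $3$. For large $k'$, the
group $H^1(\SL_n(k'),M_n)$ is the group of self-extensions of a simple rational
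$\SL_n$-module \cite[Theorem 6.6]{CPSK}. It is therefore zero.
\end{proof}

\subsection{Descent to number fields}

Fix finitely many admissible triples. Let $D$ be divisible by $6q$ and by the
orders of all their entries, and put $F_1=\Q(\mu_D)$. Using $\iota_\ell$, we
regard $W(\tau)$ as an $\ell$-adic sheaf on $X_{\overline\Q}$.

The action of $G_\Q$ raises local monodromy classes to powers given by the
cyclotomic character. By rigidity, and by the functoriality of middle
convolution, $G_{F_1}$ fixes the isomorphism class of $W(\tau)$. For
$\tau=(\omega,\omega^2,-1)$, the class is fixed by all of $G_\Q$. Indeed,
$\cS(\omega,\omega^2)$ is fixed by rigidity. An element which is non-trivial on
$\Q(\sqrt{-3})$ both inverts $\mu_3$ and interchanges $\pm\sqrt{-3}$, so it
fixes $L_\omega$.

The coordinate $z=1/x$ defines a rational tangential base point at $\infty$. It
splits $\pi_1(X)\to G_\Q$, and the image of the splitting normalizes the
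inertia group at $\infty$. This inertia group has a unique eigenline in
$W(\tau)$. By Schur's lemma, $W(\tau)$ has a unique descent $\cW_\ell(\tau)$ to
$X_{F_1}$ for which $G_{F_1}$ acts trivially on that line. For
$\tau=(\omega,\omega^2,-1)$ we descend to $X$ in the same way. The Galois
action $\rho_\infty$ at the tangential base point is upper triangular with
diagonal $1,\dots,\eps^{1-n}$. In particular
\begin{equation}\label{Det}
\det\cW_\ell(\tau)\otimes\eps^{n(n-1)/2}\quad\text{has finite order.}
\end{equation}

Let $\rho_{x,\ell}(\tau)$ be the fibre at $x\in X(\Q)$. The representation of
Theorem \ref{Family} is
\[ \rho_{x,\ell}=\rho_{x,\ell}(\omega,\omega^2,-1). \]

Let $F$ be an imaginary CM field and $c$ a complex conjugation. We call a
representation $\rho$ of $G_F$ \emph{polarized} if it has a perfect symmetric
pairing with
$\langle\rho(g)a,\rho(cgc)b\rangle=\eps^{1-n}(g)\langle a,b\rangle$.

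\begin{prop}\label{Arith}
\begin{enumerate}
\item $\cW_\ell(\tau)$ extends to a lisse sheaf over the integers away from
$D\ell$. It is pure of weight $n-1$, and its Frobenius characteristic
polynomials are independent of $\ell$. Its fibres are de Rham, with Hodge--Tate
weights independent of the point.
\item If $\alpha=1$, then $\rho_{x,\ell}(\tau)$ is polarized.
\item If $\ell\mid D$, the assertions of Proposition \ref{Geom} (3) hold for
$\rho_{x,\ell}(\tau)|_{G_{F_1}}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \cite[Theorems 5.5.4 and 8.4.1]{Kat96}, the rigid local system
$\cS(\alpha,\beta)$ comes from a pure compatible system over $\Z[\mu_D,1/D]$
occurring in the cohomology of a family of varieties. Middle convolution is the
image of a relative $H^1_c$ in $H^1$, and is also the top weight quotient of
$H^1_c$. So it preserves lisseness, purity and compatibility
\cite[Chapters 4, 5 and 8]{Kat96}. It preserves the de Rham property by
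\cite{LZ} and \cite[Theorem 1.1]{DLLZ}. We obtain a pure, de Rham, compatible
system of descents $\cW'_\ell$ over $F_1$.

We have $\cW'_\ell=\cW_\ell(\tau)\otimes\psi_\ell$, where $\psi_\ell$ is the
action on the eigenline. The $\psi_\ell$ are compatible, by
\cite[Th\'eor\`eme 9.8]{Del73} applied at $\infty$ over residue fields. So they
come from an algebraic Hecke character \cite{Hen}. This proves (1) over $F_1$;
the weight is determined by \eqref{Det}.

For $\tau=(\omega,\omega^2,-1)$ we also need compatibility over $\F_p$, for
$p\nmid D\ell\ell'$. The $\ell'$-adic companion \cite{Laf} of $\cW_\ell(\tau)$
on $X_{\F_p}$ is geometrically isomorphic to $\cW_{\ell'}(\tau)$, by what we
have just proved. It has the same normalization at $\infty$, again by
\cite{Del73}. So the two are isomorphic.

(2) Complex conjugation and duality both invert $\chi$ and the local monodromy
classes of $\cS(1,\beta)$. So $\cW^c$ and $\cW^\vee\otimes\eps^{1-n}$ are
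geometrically isomorphic. Both are normalized at $\infty$, so they are
isomorphic. This gives a pairing of some sign for each complex conjugation in
$\pi_1(X)$. The sign does not depend on the choice, since $\eps$ is $-1$ on all
of them \cite[Lemma 2.1.1]{CHT}.

Take the complex conjugation at the tangential base point. It inverts inertia
at $\infty$, so the logarithm $\cN$ of the unipotent part of the monodromy is
selfadjoint. If $\cN^{n-1}a\neq0$, then
$\langle a,\cN^{n-1}a\rangle=\langle\cN^{n-1}a,a\rangle\neq0$. Hence the
pairing is symmetric.

(3) Since $\mu_\ell\subset F_1$, the reduction of $\rho_\infty$ has image an
$\ell$-group. So in the joint residual image of $\pi_1(X_{F_1})$ on two of our
sheaves, every element of order prime to $\ell$ lies in the geometric monodromy
group. The Brauer characters therefore agree. The same argument applies to the
assertion of triviality.
\end{proof}

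\subsection{Properties of $\rho_{x,\ell}(\tau)$ at $p$}

\begin{prop}\label{Local}
Fix $\tau$, $\ell$, and a place $v\mid p$ of $F_1$.
\begin{enumerate}
\item Assume $p\nmid D\ell$. If $v(x)<0$, then $\rho_{x,\ell}(\tau)$ is
potentially Steinberg at $v$. Otherwise it is potentially unramified and pure
of weight $n-1$.
\item Let $p$ be arbitrary. For all but finitely many $a\in\Z$, the following
holds for all sufficiently large $j$. If
$1/x\in p^{a+j!}(1+p^{j!}\Z_p)$, then $\rho_{x,\ell}(\tau)$ is potentially
Steinberg at $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $K=F_{1,v}$. If $p\neq\ell$, then by \eqref{Det} a fibre is potentially
Steinberg as soon as $\cN^{n-1}\neq0$. If $p=\ell$, the same is true provided
the Hodge--Tate weights are $0,\dots,n-1$ at each embedding, for then the
subspaces $\ker\cN^i$ are weakly admissible.

(1) The sheaf is tame along the boundary. By Abhyankar's lemma, inertia acts
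through the local monodromy at the boundary point, if any, to which $x$
reduces. The image is open in that local monodromy group. Now use Proposition
\ref{Geom} (2), and \cite[1.8.4]{Del80} for purity.

(2) For $y\in K^\times$, let $\rho_{\infty,y}$ be the representation of $G_K$
at the tangent vector $y\,\partial/\partial z$. It is obtained from
$\rho_\infty$ by multiplying by the monodromy at $\infty$, raised to the Kummer
cocycle of $y$. So its successive extension classes in $H^1(K,E(1))$ are those
of $\rho_\infty$, plus non-zero multiples of the class of $y$. For all but
finitely many $a$, it follows that $\rho'=\rho_{\infty,p^a}$ is potentially
Steinberg.

A finite \'etale cover of $X_K$ is split near $z=0$ by convergent Puiseux
series. Hence for each $i$, and for $z=1/x$ small enough, the fibre at $x$ is
isomorphic to $\rho_{\infty,z}$ modulo $\varpi^i$. In the given range, $z/p^a$
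is a $j!$-th power. So, after conjugation, the fibres converge uniformly to
$\rho'$ as $j\to\infty$.

Let $p\neq\ell$. Choose $\sigma\in I_K$ with $\rho'(\sigma)$ regular unipotent.
Its eigenvalues in the fibres are roots of unity of bounded degree over
$\Q_\ell$. So it is regular unipotent in all sufficiently close fibres.

Let $p=\ell$. All fibres become semistable over one finite extension of $K$.
Indeed, inertia acts on $D_{\mathrm{pst}}$ of the underlying
$\Q_\ell$-representation through a finite group, with a $\Q_\ell$-valued
character of fixed degree. Such a group has bounded order, and $K$ has finitely
many extensions of bounded degree. Over this extension, consider Kisin's ring
of semistable lifts with Hodge--Tate weights in a fixed interval
\cite[2.5.5, 2.6.2]{Kis}. Its generic fibre carries a family of
$(\varphi,\cN)$-modules with locally constant Hodge type. So the conditions
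that $\cN^{n-1}\neq0$ and that the weights are $0,\dots,n-1$ are open. They
hold at $\rho'$, hence at all sufficiently close fibres.
\end{proof}

\section{Automorphy lifting for polarized representations}\label{Sec:P}

\begin{thm}\label{ThmP}
Let $F$ be an imaginary CM field, and let $\ell$ be any prime. Let
$\rho_0,\rho_1\colon G_F\to\GL_n(\overline\Q_\ell)$ be polarized
representations of the same type $\Sigma$, with isomorphic semisimplified
reductions. If $\rho_0$ is automorphic, then so is $\rho_1$.
\end{thm}

Let $F^+$ be the maximal totally real subfield of $F$. We use the group
$\cG_n=(\GL_n\times\GL_1)\rtimes\Z/2$ of \cite[Section 2.1]{CHT}. A
representation with a polarization is the same as a homomorphism
$G_{F^+}\to\cG_n$ inducing the quadratic character $\delta$ of $F/F^+$ on
components, with multiplier $\eps^{1-n}\delta^n$. All homomorphisms to $\cG_n$
below are of this kind. The possible images of a complex conjugation correspond
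to invertible symmetric matrices. In particular, they can always be lifted.

\subsection{Two lemmas}

\begin{lem}\label{Lattice}
After enlarging $E$, we can extend conjugates of $\rho_0,\rho_1$ to
homomorphisms $r_0,r_1\colon G_{F^+}\to\cG_n(\cO)$ with
$r_0\equiv r_1\pmod{\varpi^2}$.
\end{lem}

\begin{proof}
The midpoint, in the building of $\GL_n$, of a stable lattice and its dual
gives a stable selfdual lattice over an extension of $E$. In its reduction,
choose a maximal chain of stable isotropic subspaces, and complete it by their
orthogonals. Lift a basis adapted to this flag. Multiply the basis vectors in
the successive steps by $\eta^{-s},\dots,\eta^{s}$, where $\eta$ has small
positive valuation. The new lattice is stable and selfdual, and its reduction
is the graded space of the flag.

This reduction is the orthogonal sum of hyperbolic spaces on irreducible
representations, and of a space with no stable isotropic subspace. Over
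$\overline\F_\ell$, the latter is an orthogonal sum of distinct irreducible
representations. They are exactly the conjugate selfdual constituents of odd
multiplicity. So the isometry class of the reduction is determined by the
semisimplification. We may therefore arrange that $r_0\equiv r_1$ modulo
$\varpi$. A further ramified extension gives the result.
\end{proof}

\begin{lem}\label{Embedding}
Let $\Pi'\to\Pi$ be a surjection of compact $\ell$-adic Lie groups whose kernel
is a finite $\ell$-group. Let $G_{F^+}\to\Pi$ be a surjection. Let
$\mathcal C\subset\Pi'$ be a union of conjugacy classes of involutions, whose
image contains the images of all complex conjugations. After a succession of
solvable totally real extensions of $F^+$, there is a surjective lift
$G_{F^+}\to\Pi'$ which sends all complex conjugations into $\mathcal C$.
\end{lem}

\begin{proof}
By induction we may assume that the kernel $J$ is elementary abelian. The
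obstruction lies in $H^2(F^+,J)$, and is trivial at the real places. The
Frattini subgroup of $\Pi$ is open. So we can choose a union $L$ of solvable
totally real extensions such that $G_L$ still surjects onto $\Pi$, and all
local degrees at finite places are divisible by $\ell^\infty$.

Then $L(\sqrt{-1})$ has $\ell$-cohomological dimension at most one
\cite[II.3.3]{SerGC}. For odd $\ell$, this gives $H^2(L,J)=0$. For $\ell=2$,
the sequence $0\to J\to\mathrm{Ind}_{L(\sqrt{-1})}^LJ\to J\to0$ gives
$H^2(L,J)\cong H^3(L,J)$, and $H^3$ is detected at the real places. In both
cases the obstruction dies over a finite subextension of $L$. We replace $F^+$
by it, and choose a lift.

The map $H^1(F^+,J)\to\bigoplus_{v\in Z}H^1(F^+_v,J)$ is surjective if the
places of the finite set $Z$ have cyclic decomposition groups in the splitting
field of $J^\vee(1)$; see \cite[9.2.3]{NSW}. Take $Z$ to consist of the real
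places, together with enough finite places at which the lift is unramified and
Frobenius is very close to $1$. Modify the lift so that complex conjugations
land in $\mathcal C$, and so that these Frobenius elements approximate all the
elements of $J$. The image then surjects onto the Frattini quotient of $\Pi'$,
so it is $\Pi'$.
\end{proof}

\subsection{A family joining $\rho_0$ and $\rho_1$}

Put
\[ A=\cO[[T]],\qquad\fc=T(T-\varpi)A,\qquad A_j=A/\varpi^j\fc. \]
Evaluation at $0$ and $\varpi$ turns the pair $(r_0,r_1)$ into a homomorphism
to $\cG_n(A/\fc)$. We identify a place of $F^+$ which splits in $F$ with a
chosen place of $F$ above it.

\begin{prop}\label{Path}
After solvable totally real extensions of $F^+$, there is a constant $b$ with
the following property. For every $N$ there are a set $Q$ of at most $b$ split
places, and a homomorphism $r\colon G_{F^+}\to\cG_n(A_N)$ lifting $(r_0,r_1)$,
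such that:
\begin{enumerate}
\item $r$ is unramified outside $\Sigma\cup Q$, and satisfies \eqref{Ord} above
$\ell$.
\item For $v\in Q$, we have $\mathrm Nv\equiv1\pmod{\ell^N}$, and there are
tame characters $\psi_{v,i}\colon G_{F_v}\to A_N^\times$ with
$\det(Y-r(g))=\prod_{i=1}^n(Y-\psi_{v,i}(g))$. They are unramified modulo
$\fc$. Their values on a Frobenius lift have differences dividing $\varpi^b$.
\end{enumerate}
The set $Q$ can be chosen to avoid any given finite set. We may also assume
that $F/F^+$ is unramified at all finite places, that $4\mid[F^+:\Q]$, that the
places of $\Sigma$ are split, and that $\rho_0,\rho_1$ are Steinberg there.
\end{prop}

\begin{proof}
\emph{Step 1: the target group.}
Let $\Pi$ be the image of $G_{F^+}$ under $(r_0,r_1,\eps)$. By Lemma
\ref{Basic}, its Lie algebra is reductive, and the centre acts by scalars in
$\rho_0$ and $\rho_1$. The character $\eps$ is non-trivial on this centre. So
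the image of $G_F$ contains an element $z$ which is scalar in $\rho_0$ and
$\rho_1$, with $\eps(z)\neq1$.

Inertia at a place of $\Sigma$ prime to $\ell$ gives a nilpotent element of the
Lie algebra which is regular in both $\rho_0$ and $\rho_1$. By the
Jacobson--Morozov theorem it lies in a copy of $\mathfrak{sl}_2(\Q_\ell)$. So
$\Pi$ contains a compact open subgroup $\Gamma$ of $\SL_2(\Q_\ell)$, on which
$\eps=1$ and both $\rho_i$ are isomorphic to $\Sym^{n-1}$.

Enlarging $E$, choose $g(T)\in\SL_n(E[T])$ such that $g(0)=1$ and $g(\varpi)$
conjugates $\rho_0|_\Gamma$ to $\rho_1|_\Gamma$. After shrinking $\Gamma$, the
group $g(T)\rho_0(\Gamma)g(T)^{-1}$ lies in $1+\varpi M_n(A)$. By Zariski
density, it contains finitely many elements $h_i$, each with $n$ distinct
eigenvalues in $\cO$, which span $M_n(A[1/\ell])$. Using Hensel's lemma, choose
$e\ge1$ such that:
\begin{itemize}
\item $\varpi^eM_n(A)\subset\sum_iAh_i$, and $2(\eps(z)-1)$ divides $\varpi^e$;
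\item every $\Phi\equiv h_i\pmod{\varpi^e}$ has $n$ eigenvalues in $A$, with
differences dividing $\varpi^e$, and with spectral projectors in
$\varpi^{-e}M_n(A)$.
\end{itemize}
Put $C=4e$.

Lift the following elements of $\Pi$ to $\cG_n(A)\times\Z_\ell^\times$ by
linear interpolation in $T$: finitely many topological generators, the element
$z$, and one complex conjugation for each real place. The lift of $z$ is
scalar, and the lifts of complex conjugations are involutions. Let $\cH$ be the
closed subgroup generated by these lifts and the $h_i$.

By Lemma \ref{Lattice}, the generators are constant modulo $\varpi$. The group
$1+\varpi M_n(A/\varpi^j)$ is locally finite, so $\cH$ has finite image modulo
each $\varpi^j$. Let $\Pi'$ be the image of $\cH$ in
$\cG_n(A_{3C})\times\Z_\ell^\times$. Since
$\varpi^j\fc=\fc\cap\varpi^jA$, the kernel of $\Pi'\to\Pi$ is a finite
$\ell$-group.

\emph{Step 2: a first approximation.}
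By Lemma \ref{Embedding}, after base change we have a surjection
$G_{F^+}\to\Pi'$. It gives a lift $r^{(3C)}$ of $(r_0,r_1)$ to $A_{3C}$. Make a
further solvable base change, preserving surjectivity, so that the last
sentence of the proposition holds and $r^{(3C)}$ is unramified outside
$\Sigma$. We also arrange that, for $v\in\Sigma$, both $r^{(3C)}|_{G_{F_v}}$
and a family $s_v$ given by Lemma \ref{LocalPath} are trivial modulo
$\varpi^{3C}$. They agree modulo $\fc$, so $s_v$ is a lift of
$r^{(3C)}|_{G_{F_v}}$ to $A$. The field is now fixed.

\emph{Step 3: the set $Q$.}
Let $\mathfrak g=\ad r^{(3C)}\otimes A/\varpi^{2C}$. This is a profinite module
on which $G_{F^+}$ acts through a finite quotient. Let $\mathfrak g^*$ be its
discrete Cartier dual. Let $L/F$ be a finite extension, Galois over $F^+$ and
unramified outside $\Sigma$, which trivializes $\mathfrak g^*$ and
$r^{(3C)}\bmod\varpi^{3C}$. All cocycles with values in $\mathfrak g^*$ which
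are unramified outside $\Sigma$ factor through one finite group
$\Gal(L'/F^+)$. Indeed, $L$ has only finitely many abelian extensions of given
exponent unramified outside $\Sigma$.

Call $\sigma\in G_F$ \emph{good} if its image in $\Pi'$ is one of the $h_i$. In
particular $\eps(\sigma)=1$. For each element of $\Gal(L'/F^+)$ which is the
image of a good element, choose a place with this Frobenius, whose norm is
congruent to $1$ modulo a high power of $\ell$ depending on $N$. These places
form $Q$, and $\#Q\leq[L':F^+]$.

We claim that $\varpi^C$ kills every class
$\phi\in H^1(G_{F^+,\Sigma\cup Q},\mathfrak g^*)$ which is trivial at $Q$. Such
a class is unramified at $Q$, and $\phi(\sigma)\in(\sigma-1)\mathfrak g^*$ for
every good $\sigma$. If $\sigma'$ is in the kernel of $G_{F^+}\to\Pi'$, then
$\sigma'\sigma$ is good too. So $\phi(\sigma')\in(\sigma-1)\mathfrak g^*$. Thus
$\phi(\sigma')$ annihilates each $Ah_i$, and $\varpi^e\phi(\sigma')=0$. Hence
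$\varpi^e\phi$ is inflated from $\Pi'$. The element $z$ is central in a
subgroup of $\Pi'$ of index two, and acts on $\mathfrak g^*$ by $\eps(z)$. So
$2(\eps(z)-1)$ kills $H^1(\Pi',\mathfrak g^*)$. This proves the claim.

Let $H^2_c(\mathfrak g)$ be the cohomology of $G_{F^+,\Sigma\cup Q}$ relative
to the decomposition groups at $\Sigma$, $Q$ and the real places. By
Poitou--Tate duality, the claim says that
\begin{equation}\label{Kill}
\varpi^CH^2_c(\mathfrak g)\subset\mathrm{Im}
\Bigl(\bigoplus\nolimits_{v\in Q}H^1(F_v,\mathfrak g)\to H^2_c(\mathfrak g)\Bigr).
\end{equation}

\emph{Step 4: successive approximation.}
Suppose $3C\leq j<N$, and we have a homomorphism $r^{(j)}$ over $A_j$ with the
following properties. It agrees with $r^{(3C)}$ over $A_{2C}$, and is
unramified outside $\Sigma\cup Q$. At $v\in\Sigma$, it lifts to a conjugate of
$s_v$. At $v\in Q$, the images of Frobenius and of a generator of tame inertia
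lift to commuting elements $\Phi,\Theta\in\GL_n(A)$. By the congruence on
$\mathrm Nv$, this pair defines a representation of $G_{F_v}$ over $A_{j+2C}$.
Choose lifts at the real places as well.

The obstruction to lifting $r^{(j)}$ to $A_{j+2C}$, with these local
restrictions up to conjugacy, is a class $o\in H^2_c(\mathfrak g)$. The
obstruction to lifting its reduction from $A_{j-C}$ to $A_{j+C}$ is
$\varpi^Co$. By \eqref{Kill}, the latter vanishes after we change the local
lifts at $Q$. So we obtain a lift over $A_{j+C}$, of the required form at
$\Sigma$.

At $v\in Q$, it is given by a pair which commutes over $A_{j+C}$. Lift the pair
to matrices $\Phi,\Theta$ over $A$. Let $\phi_i$ and $P_i$ be the eigenvalues
and projectors of $\Phi$. Then $\Theta'=\sum_iP_i\Theta P_i$ commutes with
$\Phi$, and
\[
\Theta-\Theta'=\sum_{i\neq i'}(\phi_i-\phi_{i'})^{-1}P_i(\Phi\Theta-\Theta\Phi)P_{i'}
\in\varpi^{j+C-3e}\fc\,M_n(A).
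\]
So the induction hypothesis holds for $j+e$. We continue until $j\geq N$. The
eigenvalues $\phi_i$ and $\Tr(P_i\Theta')\in1+\varpi\fc$ define the characters
$\psi_{v,i}$.
\end{proof}

\subsection{Automorphic forms on a definite unitary group}

Work over the field given by Proposition \ref{Path}. From now on,
\emph{bounded} means bounded independently of $N$.

Write $\rho_0=\rho_{\pi_0,\ell}$. Then $\pi_0$ is conjugate selfdual. By
\cite{Car}, it is Steinberg above $\ell$, hence ordinary. By \cite{Lab}, it
descends to the definite unitary group over $F^+$ which is quasi-split at all
finite places.

Choose a level $U$ which is Iwahori at $\Sigma$, small enough at one auxiliary
split place to make all stabilizers trivial, and hyperspecial elsewhere. Let
$S$ consist of $\Sigma$ and the auxiliary place. Let $U_0(Q)$ be the subgroup
which is Iwahori at $Q$. Let $U_1(Q)$ be its normal subgroup with quotient
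$\Delta$, the maximal $\ell$-power quotient of $\prod_{v\in Q}(k_v^\times)^n$.

Let $M,M_0,M_1$ be the ordinary parts of the spaces of $\cO$-valued automorphic
forms of levels $U,U_0(Q),U_1(Q)$, localized at the residual eigensystem of
$\pi_0$. We use the following standard facts; see \cite{CHT}, \cite{Ger},
\cite{NT}, \cite[Section 2.2]{ACC}.
\begin{itemize}
\item $M_1$ is free over $\cO[\Delta]$, and
$M_1\otimes_{\cO[\Delta]}\cO\cong M_0$.
\item There is a continuous conjugate selfdual pseudocharacter of
$G_{F,S\cup Q}$ with values in the reduced unramified Hecke algebra of $M_1$.
Its specializations come from representations which satisfy \eqref{Ord} above
$\ell$.
\item For $v\in Q$, its restriction to $W_{F_v}$ is a sum of $n$ characters
with values in commuting Hecke operators. On inertia they are given by
$\Delta$. We denote their values on the chosen Frobenius lift by $u_{v,i}$.
\end{itemize}
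Let $\T\subset\mathrm{End}(M_1)$ be the algebra generated by all these
operators.

Put $\overline A=A/\varpi^N$. The characters $\psi_{v,i}$ make it an
$\cO[\Delta]$-algebra. Let $P\subset\T\times\overline A$ be the
$\cO[\Delta]$-subalgebra generated by the pairs
$(u_{v,i},\psi_{v,i}(\Frob_v))$, and by the pairs of corresponding coefficients
of the characteristic polynomials of all $g\in G_F$. Let
$\lambda\colon P\to\overline A$ be the second projection, and let
$\lambda_0\colon P\to\cO/\varpi^N$ be its value at $T=0$.

\begin{lem}\label{Cotangent}
The module $\Omega=\Omega_{P/\cO[\Delta]}\otimes_{P,\lambda_0}\cO/\varpi^N$ has
bounded length.
\end{lem}

\begin{proof}
The pseudocharacter over $P$ factors through the maximal pro-$\ell$ extension,
unramified outside $S\cup Q$, of a fixed number field. By class field theory,
its Galois group over $F$ has a bounded number of generators. The ring of
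invariants of a fixed number of matrices is generated by finitely many
coefficients of characteristic polynomials \cite{Don}. Their values are
integral over $\cO$, since $r$ is constant modulo $\varpi$. Hence $P$ is finite
over $\cO$, and has a bounded number of generators as an algebra.

It remains to bound the exponent of $\Omega$. Let
$\partial\colon P\to\varpi^{-N}\cO/\cO$ be a derivation at $\lambda_0$ which
kills $\cO[\Delta]$. At each of the following steps, we may multiply $\partial$
by a bounded power of $\varpi$.

We use the comparison theorem of \cite[Section 2.2]{NT}. It says that first
order deformations of $\rho_0$ and of its pseudocharacter, with coefficients in
$E/\cO$, agree up to a power of $\ell$ depending only on $\rho_0(G_F)$. So
$\partial$ is given on characteristic polynomials by a cocycle
$\xi\colon G_{F,S\cup Q}\to\ad\rho_0\otimes E/\cO$. Its class is conjugate
selfdual, and is killed by $\varpi^N$.

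The trace of the product of any $g\in G_F$ with the left side of \eqref{Ord}
vanishes in $P$. Since $\rho_0(G_F)$ spans a lattice in $M_n(E)$, we may assume
that the deformation defined by $\xi$ satisfies \eqref{Ord}.

Let $v\in Q$ and $\sigma\in I_{F_v}$, and put $\Phi=\rho_0(\Frob_v)$. Since
$\mathrm Nv\equiv1\pmod{\ell^N}$, the matrix $\xi(\sigma)$ commutes with
$\Phi$. In $P$, the difference of the traces of $\Frob_v^j\sigma$ and
$\Frob_v^j$ is $\sum_iu_{v,i}^j(\delta_i-1)$, with $\delta_i\in\Delta$. It is
killed by $\partial$, so $\Tr(\Phi^j\xi(\sigma))=0$ for all $j$. The
discriminant of $\Phi$ has bounded valuation. So we may assume $\xi(\sigma)=0$.
By conjugate selfduality, the same applies at $v^c$.

Thus $\xi$ lies in a module $\mathcal Z$ which does not depend on $N$. It is
the module of cocycles of $G_{F,S}$ with conjugate selfdual class which satisfy
the linearization of \eqref{Ord}. The divisible part of $\mathcal Z$ comes from
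$E$-valued cocycles with the same properties. These define semistable
deformations. The Weil--Deligne representations of $\rho_0$ are pure, hence
generic, so their classes lie in $H^1_f(F^+,\ad r_0)$
\cite[Section 1]{NT}. This group is zero by \cite[Theorem A]{NT}, which applies
to any regular algebraic conjugate selfdual cuspidal representation with a
Steinberg component.

So $\mathcal Z$ has finite image in cohomology, and we may assume that $\xi$ is
a coboundary. Then $\partial$ kills all coefficients of characteristic
polynomials. Using the discriminant of $\Phi$ once more, we may assume that it
kills the $u_{v,i}$. Then $\partial=0$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmP}}

We say that a sequence of vectors, defined modulo powers of $\varpi$ tending to
infinity, is \emph{persistent} if some fixed power of $\varpi$ divides only
finitely many of them.

Let $B=P\otimes_{\cO[\Delta]}\overline A$, and let $I$ be the kernel of the map
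$B\to\overline A$ induced by $\lambda$. Then
$I\otimes_B\cO/\varpi^N\cong\Omega$. The Fitting ideal of $I$ annihilates $I$,
and its image in $\cO/\varpi^N$ is the Fitting ideal of $\Omega$. By Lemma
\ref{Cotangent}, there is $\theta\in B$ with $I\theta=0$, whose image in
$\cO/\varpi^N$ is a fixed power $\varpi^{b'}$.

For $v\in Q$, the representation $\pi_{0,v}$ is an irreducible unramified
principal series. So every ordering of its Satake parameters occurs as a system
of eigenvalues of the $u_{v,i}$. Hence $\pi_0$ gives a vector
$f_0\in M_0\setminus\varpi M_0$ on whose reduction modulo $\varpi^N$ the ring
$P$ acts by $\lambda_0$. Lift it to
$\tilde f\in M_1\otimes_{\cO[\Delta]}\overline A$, and put $f=\theta\tilde f$.
Then $P$ acts on $f$ by $\lambda$, and $f(0)=\varpi^{b'}f_0$.

The $\overline A$-module $M_1\otimes_{\cO[\Delta]}\overline A$ is free. Choose
a basis and expand
\[ f=\sum_{j\geq0}f^{[j]}(T-\varpi)^j. \]
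Since $f(0)$ is not divisible by $\varpi^{b'+1}$, neither is $f^{[j]}$ for some
$j\leq b'$. Pass to a subsequence of $N$. We can then find a fixed $j$ such
that $f^{[j]}$ is persistent, while the earlier coefficients vanish modulo
$\varpi^{N'}$, with $N'\to\infty$. The element $T-\varpi$ is not a zero divisor
in $A/\varpi^{N'}$. Divide $f$ by $(T-\varpi)^j$ and put $T=\varpi$. We obtain
a persistent sequence $f_1\in M_0/\varpi^{N'}$ on which $P$ acts by the
eigenvalues of $\rho_1$.

It remains to remove $Q$ from the level. Modulo $\varpi^{N'}$, the
Iwahori--Hecke algebra at $v\in Q$ is the group algebra of
$\Z^n\rtimes S_n$, and the $u_{v,i}$ are the standard generators of $\Z^n$. Let
$a_{v,i}$ be their eigenvalues on $f_1$. The vector
$f_2=\sum_{w\in S_n^Q}wf_1$ lies in $M/\varpi^{N'}$. The operator
\[ \prod_{v\in Q}\prod_{i\neq i'}(u_{v,i}-a_{v,i'}) \]
kills $wf_1$ for $w\neq1$, and multiplies $f_1$ by a scalar of bounded
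valuation. Hence $f_2$ is persistent.

The compact module $M$ does not depend on $N$. A limit point of the $f_2$ is a
non-zero eigenform whose Galois representation is $\rho_1$. Since $\rho_1$ is
irreducible, the base change of this form to $\GL_n$ is cuspidal \cite{Lab}.
Solvable descent finishes the proof. \qed

\section{Automorphy lifting without a polarization}\label{Sec:N}

\begin{thm}\label{ThmN}
Let $\ell$ be odd, and let $F$ be a CM field containing $\mu_\ell$. Let
$\rho_0,\rho_1\colon G_F\to\GL_n(\cO)$ have the same type $\Sigma$ and the same
reduction $\overline\rho$. Assume:
\begin{enumerate}
\item $H=\overline\rho(G_F)$ is large.
\item There are infinitely many primes $p$, split completely in $F$, such that
$\overline\rho(\Frob_v)$ has $n$ distinct eigenvalues for all $v\mid p$.
\item $\rho_0\cong\rho_{\pi,\ell}$, where $\pi$ is cuspidal of weight zero, and
$\pi_v$ is a twist of the Steinberg representation for all $v\mid\ell$.
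\end{enumerate}
Then $\rho_1$ is automorphic.
\end{thm}

Condition (2) implies that $\overline\rho$ is decomposed generic in the sense
of \cite[Definition 4.3.1]{ACC}. We follow \cite[Section 6]{ACC}. Since
$\rho_0$ and $\rho_1$ have the same type, we need no Ihara avoidance, and the
level away from $\ell$ can be arbitrary. The hypotheses $\ell>n$ and
$\zeta_\ell\notin F$ then matter only at the Taylor--Wiles places. They are
replaced by Lemmas \ref{TW} and \ref{Old}.

\subsection{The setting}

Make a solvable base change preserving (1) and (2). We may then assume that
$[F^+:\Q]>1$, and that $F$ contains an imaginary quadratic field in which
$\ell$ splits. We may also assume that the $\rho_i$ are Steinberg at $\Sigma$
and unramified elsewhere, and that $\pi_v$ is the Steinberg representation for
$v\mid\ell$. In particular $\pi$ is ordinary.

Choose a neat level $K$, Iwahori above $\ell$, with $\pi^K\neq0$. Let $S$ be
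the set of all places above a finite set of primes, outside which $F$ is
unramified and $K$ is hyperspecial. We assume $S\supset\Sigma$. Let $C_0$ be
the dual of the ordinary part of $R\Gamma(X_K,\cO)$, localized at
$\overline\rho$. Here $X_K$ is the locally symmetric space of \cite{ACC}. Put
$l_0=n[F^+:\Q]-1$.

For $v\in S$ prime to $\ell$, let $R_v$ be the unrestricted lifting ring of
$\overline\rho|_{G_{F_v}}$. For $v\mid\ell$, let $R_v$ classify the lifts which
satisfy \eqref{Ord} and whose characteristic polynomial on inertia is
$\prod_i(Y-\eps^{1-i})$. Put
$R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S}R_v$.

A \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of places outside
$S$, of degree one and with distinct residue characteristics, such that
$\mathrm Nv\equiv1\pmod{\ell^N}$ and $\overline\rho(\Frob_v)$ has $n$ distinct
eigenvalues. We fix an ordering of these eigenvalues. Define $K_0(Q)$, $K_1(Q)$
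and $\Delta$ as in Section \ref{Sec:P}. Let $R_Q$ be the deformation ring for
$G_{F,S\cup Q}$ with the conditions $R_v$. Inertia at $Q$ makes it an
$\cO[\Delta]$-algebra.

We use the following results of \cite{ACC}. They assume neither $\ell>n$ nor
$\zeta_\ell\notin F$.
\begin{enumerate}
\item[(A)] The cohomology of $C_0[1/\ell]$ lies in $l_0+1$ consecutive degrees.
Its systems of eigenvalues come from cuspidal representations of weight zero
(Theorem 2.4.10).
\item[(B)] Localize the ordinary complex of level $K_1(Q)$ at $\overline\rho$
and at the chosen orderings. Its algebra of unramified Hecke operators and
diamond operators is a quotient of $R_Q$ as an $\cO[\Delta]$-algebra, up to an
ideal whose nilpotence degree is bounded in terms of $n$ and $[F:\Q]$
(Theorems 3.1.1 and 5.5.1, combined as in Section 6.6).
\end{enumerate}

\subsection{Taylor--Wiles places}

\begin{lem}\label{TW}
There is an integer $h$ with the following property. For every large $N$, there
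is a Taylor--Wiles set $Q$ of level $N$ and size $h$ such that $R_Q$, framed at
$S$, is generated over $R^{\mathrm{loc}}$ by $g=hn-n^2[F^+:\Q]$ elements.
\end{lem}

\begin{proof}
Let $H^1_Q$ be the group of classes in $H^1(G_{F,S},\ad\overline\rho(1))$ which
are trivial at $Q$. By the Greenberg--Wiles formula, the number of generators
needed is
\[ \dim H^1_Q-\dim H^0(F,\ad\overline\rho(1))+n\,\#Q-n^2[F^+:\Q]. \]
Since $\mu_\ell\subset F$, the $H^0$ has dimension one. Put
$F_N=F(\mu_{\ell^N})$. It is a cyclic $\ell$-extension of $F$, so
$\overline\rho(G_{F_N})=H$. The classes which die over $F_N$ therefore form the
line $H^1(F_N/F,k)$. It suffices to detect every other class $\phi$ at a
Taylor--Wiles place.

Since $H^1(H,\ad\overline\rho)=0$, there is $\sigma'\in G_{F_N}$ with
$\overline\rho(\sigma')=1$ and $\phi(\sigma')\neq0$. Since $H$ is large, there
is $\sigma\in G_{F_N}$ such that $\overline\rho(\sigma)$ has distinct
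eigenvalues and $\Tr(\overline\rho(\sigma)\phi(\sigma'))\neq0$. Then
$\phi(\sigma)$ or $\phi(\sigma'\sigma)$ lies outside
$(\sigma-1)\ad\overline\rho$. The Chebotarev density theorem gives the required
place.
\end{proof}

\begin{lem}\label{Old}
The trace map from level $K_0(Q)$, localized at $\overline\rho$ and at the
chosen orderings, to level $K$, localized at $\overline\rho$, is a
quasi-isomorphism.
\end{lem}

\begin{proof}
It suffices to treat one place at a time, and cohomology with coefficients in
$k$. The Iwahori--Hecke algebra is $k[\Z^n\rtimes S_n]$. Let $i$ be the
pullback and $t$ the trace. We have $it=\sum_{w\in S_n}w$. For $a\in k[\Z^n]$,
the composite $tai$ is the spherical operator $\sum_ww(a)$.

Since the eigenvalues are distinct, $S_n$ acts simply transitively on the
maximal ideals of $k[\Z^n]$ above the Satake parameter of $\overline\rho$.
Choose $a$ which is $1$ at the chosen ideal and $0$ at the others, to high
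order. On the localized cohomology, $a$ is an idempotent, $awa=0$ for $w\neq1$,
and $\sum_ww(a)=1$. Hence $aita=a$ and $tai=1$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmN}}

By (B) and the two lemmas, the patching construction of
\cite[Section 6.4]{ACC} applies. Let $S_\infty$ be a power series ring over
$\cO$ in $n^2\#S-1+hn$ variables, with augmentation ideal $\mathfrak a$. Put
$R_\infty=R^{\mathrm{loc}}[[Y_1,\dots,Y_g]]$. We obtain a perfect
$S_\infty$-complex $C_\infty$ with
$C_\infty\otimes^{\mathbf L}S_\infty/\mathfrak a\cong C_0$. We also obtain a
finite $S_\infty$-algebra $\T_\infty$ of endomorphisms of $C_\infty$, and a
surjection from $R_\infty$ onto a quotient of $\T_\infty$ by a nilpotent ideal.
It factors through an $S_\infty$-algebra whose quotient by $\mathfrak a$ is
$R_\emptyset$. Let $y_0,y_1$ be the points of $\Spec R_\infty[1/\ell]$ defined
by $\rho_0,\rho_1$.

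For $v\mid\ell$, the space $\Spec R_v[1/\ell]$ is, as a set, a closed subset of
the space of semistable lifts with Hodge--Tate weights $0,\dots,n-1$. Let
$R'_\infty$ be obtained from $R_\infty$ by using these semistable rings
instead. All Weil--Deligne representations of $\rho_0$ are pure, hence generic.
By \cite{Kis} and \cite[Section 1.2]{All}, the ring $R'_\infty[1/\ell]$ is
regular at $y_0$, of dimension
\[ n^2\#S+n(n-1)[F^+:\Q]+g=\dim S_\infty[1/\ell]-l_0. \]
Let $Z$ be its unique irreducible component through $y_0$.

By Lemma \ref{LocalPath}, we may assume that our base change was chosen so that
$\rho_0$ and $\rho_1$ are joined at each $v\in\Sigma$ by a family of lifts of
$\overline\rho$ over $\cO[[T]]$, semistable if $v\mid\ell$. At the other places
of $S$, interpolate Frobenius linearly. Interpolate the coordinates $Y_i$ in
the same way. This gives an irreducible curve through $y_0$ and $y_1$. Hence
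$y_1\in Z$.

Localize $C_\infty$ at $\mathfrak a$, complete, and take the summand belonging
to $y_0$. It is non-zero because of $\pi$. By (A), it is represented by a
complex of free modules in $l_0+1$ consecutive degrees. By
\cite[Lemma 6.2]{CG}, its support has codimension at most $l_0$. So the support
of $H^*(C_\infty)$ has dimension at least $\dim Z$ at $y_0$. It therefore
contains $Z$, and hence $y_1$.

Since $y_1$ lies above $\mathfrak a$, Nakayama's lemma, applied in the highest
degree in which it occurs, shows that $y_1$ is in the support of
$H^*(C_0)[1/\ell]$. By (A), $\rho_1$ is automorphic. Solvable descent finishes
the proof. \qed

\section{Proof of Theorems \ref{Main} and \ref{Family}}\label{Sec:Proof}

\subsection{The choice of the parameters}

Fix $q$ as in Proposition \ref{Large}. Let $\beta_2$ and $\beta_3$ be roots of
unity whose orders exceed $4n$ and are powers of $2$ and $3$, respectively.
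Consider the following admissible triples $\tau_i$ and primes $\ell_i$:
\[
\begin{array}{c|c|c}
i&\tau_i&\ell_i\\ \hline
1&(1,\beta_2,-1)&2\\
2&(1,\beta_2\beta_3,-1)&3\\
3&(1,\beta_3,-1)&2\\
4&(1,\beta_3,-\zeta_q)&q\\
5&(\omega,\omega^2,-\zeta_q)&3\\
6&(\omega,\omega^2,-1)&q
\end{array}
\]
For $i\geq2$, the triples $\tau_{i-1}$ and $\tau_i$ have the same reduction in
characteristic $\ell_i$. The triple $\tau_1$ reduces to $(1,1,1)$ in
characteristic $2$. Choose $D$ for these six triples. Let $S_0$ consist of the
primes dividing $D$ and two further primes.

By Proposition \ref{Local}, there is a non-empty open set
$\mathcal U\subset\prod_{p\in S_0}(\Q_p\setminus\Z_p)$ with the following
property. If $x\in X(\Q)\cap\mathcal U$, then $\rho_{x,\ell}(\tau_i)$ is
potentially Steinberg above $S_0$ for all $i$ and all $\ell\in\{2,3,q\}$.

Put $F=F_0(\mu_D)$. Let $\Sigma$ be the set of places of $F$ dividing the
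denominator $y$ of $x$. Write
$\rho^{(i)}_\ell=\rho_{x,\ell}(\tau_i)|_{G_F}$. It has type $\Sigma$ for
$\ell\in\{2,3,q\}$.

Let $\widetilde F$ be the Galois closure of $F$ over $\Q$. By Hilbert's
irreducibility theorem \cite[Chapters 9 and 10]{SerMW}, the following hold for
$x$ outside a thin set.
\begin{itemize}
\item For $i=5,6$, the residual image of $\rho^{(i)}_{\ell_i}$ is that of
$\pi_1(X_F)$.
\item For $i=5,6$, the image of $G_{\widetilde F}$ on the sum of all
$G_\Q$-conjugates of this residual representation contains the geometric
monodromy group of that sum.
\item The Zariski closure of the image of $\rho^{(6)}_q$ contains $\SL_n$.
\end{itemize}
By Proposition \ref{Large} and the Chebotarev density theorem, conditions (1)
and (2) of Theorem \ref{ThmN} hold for the reductions of $\rho^{(5)}_3$ and
$\rho^{(6)}_q$.

\subsection{The polarized members}

Let $\mathcal E/\Q$ be an elliptic curve with $j$-invariant $(y^a+16)^3/y^a$,
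where $a\geq13$. It has a rational point of order two. Its reduction is
potentially multiplicative at the primes dividing $y$, and potentially good at
all other primes. Only finitely many $j$-invariants are non-modular over $F^+$
\cite[Theorem 5]{FLS}. So we may choose $a$ such that $\mathcal E$ is modular
over $F^+$.

By symmetric power functoriality for Hilbert modular forms \cite{NTsym}, and by
quadratic base change,
\[ \rho^{(0)}_2=\Sym^{n-1}H^1_{\text{\'et}}(\mathcal E_{\overline\Q},\overline\Q_2)|_{G_F} \]
is automorphic. It is polarized and of type $\Sigma$, and its semisimplified
reduction is trivial.

For $1\leq i\leq4$, the representations $\rho^{(i-1)}_{\ell_i}$ and
$\rho^{(i)}_{\ell_i}$ satisfy the hypotheses of Theorem \ref{ThmP}, by
Proposition \ref{Arith}. Automorphy of $\rho^{(i)}_\ell$ is independent of
$\ell\in\{2,3,q\}$, since these representations are compatible and irreducible.
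By induction, $\rho^{(4)}_\ell$ is automorphic.

\subsection{The members without a polarization}

Apply Lemma \ref{Basic} (2) to $\rho^{(4)}_2$. It shows that the corresponding
automorphic representation is a twist of the Steinberg representation above
$3$. By Theorem \ref{ThmN} with $\ell=3$, the representation $\rho^{(5)}_3$ is
automorphic. Its automorphic representation is a twist of the Steinberg
representation above $q$, by the same lemma. By Theorem \ref{ThmN} with
$\ell=q$, the representation $\rho^{(6)}_q$ is automorphic.

This representation is irreducible, and is the restriction of
$\rho_{x,q}|_{G_{F_0}}$ along the abelian extension $F/F_0$. By solvable
descent, there is a cuspidal representation $\pi_x$ of $\GL_n(\A_{F_0})$ of
weight zero with $\rho_{\pi_x,q}\cong\rho_{x,q}|_{G_{F_0}}$.

\subsection{End of the proof}

Let $\ell$ be any prime. The set $S_0$ contains a prime not dividing $D\ell$.
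By Proposition \ref{Local} (1) and Lemma \ref{Basic} (1), the representation
$\rho_{x,\ell}$ is irreducible on every open subgroup. By compatibility,
$\rho_{\pi_x,\ell}\cong\rho_{x,\ell}|_{G_{F_0}}$.

The image of $\rho_{\pi_x,q}$ is Zariski dense in $\GL_n$, since its closure
contains $\SL_n$ and its determinant has infinite order. So the Frobenius
characteristic polynomials are Zariski dense among monic polynomials of degree
$n$. Hence, for every $\ell$, the identity component of the Zariski closure of
the image has rank $n$. A connected irreducible subgroup of $\GL_n$ of rank $n$
is $\GL_n$.

The assertions on the local components follow from Lemma \ref{Basic} (2),
applied with $\ell=2$ and $\ell=3$. This proves Theorem \ref{Family}.

Finally, a thin set cannot contain all rational points of a non-empty open
subset of a finite product of fields $\Q_p$. So we can choose $x$ as above with
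denominator divisible by any given finite set of primes. The finite set of
places at which $\pi_x$ is a twist of the Steinberg representation is unchanged
by twisting. It can be made to contain $S$, and to be arbitrarily large. This
gives infinitely many twist classes, and proves Theorem \ref{Main}. \qed

\begin{thebibliography}{99}\small

\bibitem{All} P.~Allen, \emph{Deformations of polarized automorphic Galois
representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).

\bibitem{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung,
J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM
fields}, Ann. of Math. 197 (2023).

\bibitem{AKT} P.~Allen, C.~Khare, J.~Thorne, \emph{Modularity of
$\GL_2(\F_p)$-representations over CM fields}, Camb. J. Math. 11 (2023).

\bibitem{AGG} A.~Ash, D.~Grayson, P.~Green, \emph{Computations of cuspidal
cohomology of congruence subgroups of $\SL(3,\Z)$}, J. Number Theory 19 (1984).

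\bibitem{Bad} A.~I.~Badulescu, \emph{Global Jacquet--Langlands correspondence,
multiplicity one and classification of automorphic representations}, Invent.
Math. 172 (2008).

\bibitem{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the
Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{Car} A.~Caraiani, \emph{Monodromy and local-global compatibility for
$l=p$}, Algebra Number Theory 8 (2014).

\bibitem{CPSK} E.~Cline, B.~Parshall, L.~Scott, W.~van der Kallen,
\emph{Rational and generic cohomology}, Invent. Math. 39 (1977).

\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some
$l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math.
IH\'ES 108 (2008).

\bibitem{Dar} H.~Darmon, \emph{Rigid local systems, Hilbert modular forms, and
Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem{Del73} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles
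des fonctions $L$}, Lecture Notes in Math. 349 (1973).

\bibitem{Del80} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math.
IH\'ES 52 (1980).

\bibitem{Det} M.~Dettweiler, \emph{On the middle convolution of local systems},
arXiv:0810.3334.

\bibitem{DR} M.~Dettweiler, S.~Reiter, \emph{An algorithm of Katz and its
application to the inverse Galois problem}, J. Symbolic Comput. 30 (2000).

\bibitem{DR07} M.~Dettweiler, S.~Reiter, \emph{Middle convolution of Fuchsian
systems and the construction of rigid differential systems}, J. Algebra 318
(2007).

\bibitem{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu, X.~Zhu, \emph{Logarithmic
Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36
(2023).

\bibitem{Don} S.~Donkin, \emph{Invariants of several matrices}, Invent. Math.
110 (1992).

\bibitem{DT} A.~Dotto, J.~Thorne, \emph{On the modularity of residually
reducible Galois representations of rank 2}, arXiv:2610.41764.

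\bibitem{FKP} N.~Fakhruddin, C.~Khare, S.~Patrikis, \emph{Lifting and
automorphy of reducible mod $p$ Galois representations over global fields},
Invent. Math. 228 (2022).

\bibitem{FLS} N.~Freitas, B.~Le Hung, S.~Siksek, \emph{Elliptic curves over
real quadratic fields are modular}, Invent. Math. 201 (2015).

\bibitem{vGT} B.~van Geemen, J.~Top, \emph{A non-selfdual automorphic
representation of $\GL_3$ and a Galois representation}, Invent. Math. 117
(1994).

\bibitem{Ger} D.~Geraghty, \emph{Modularity lifting theorems for ordinary
Galois representations}, Math. Ann. 373 (2019).

\bibitem{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor, J.~Thorne, \emph{On the rigid
cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem{Hen} G.~Henniart, \emph{Repr\'esentations $\ell$-adiques
ab\'eliennes}, Progr. Math. 22 (1982).

\bibitem{IKM} T.~Ito, T.~Koshikawa, Y.~Mieda, \emph{Galois representations
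associated with a non-selfdual automorphic representation of $\GL(3)$},
arXiv:1811.11544.

\bibitem{Kat88} N.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy
groups}, Ann. of Math. Stud. 116 (1988).

\bibitem{Kat96} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139
(1996).

\bibitem{KM} G.~Kemper, G.~Malle, \emph{The finite irreducible linear groups
with polynomial ring of invariants}, Transform. Groups 2 (1997).

\bibitem{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings},
J. Amer. Math. Soc. 21 (2008).

\bibitem{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries
discr\`etes}, in: On the stabilization of the trace formula, Int. Press (2011).

\bibitem{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de
Langlands}, Invent. Math. 147 (2002).

\bibitem{LP} M.~Larsen, R.~Pink, \emph{Finite subgroups of algebraic groups},
J. Amer. Math. Soc. 24 (2011).

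\bibitem{LZ} R.~Liu, X.~Zhu, \emph{Rigidity and a Riemann--Hilbert
correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem{Mia} K.~Miagkov, \emph{Potential automorphy of certain non self-dual
3-dimensional Galois representations}, arXiv:2405.02970.

\bibitem{MT} K.~Miagkov, J.~Thorne, \emph{Automorphy lifting with adequate
image}, arXiv:2203.04520.

\bibitem{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg, \emph{Cohomology of number
fields}, 2nd ed., Springer (2008).

\bibitem{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic
Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem{NTsym} J.~Newton, J.~Thorne, \emph{Symmetric power functoriality for
Hilbert modular forms}, arXiv:2212.03595.

\bibitem{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually
reducible case}, J. Amer. Math. Soc. 35 (2022).

\bibitem{PR} B.~Perrin-Riou, \emph{Repr\'esentations $p$-adiques ordinaires},
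Ast\'erisque 223 (1994).

\bibitem{Qia} L.~Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math.
231 (2023).

\bibitem{RW} D.~Ramakrishnan, S.~Wang, \emph{A cuspidality criterion for the
functorial product on $\GL(2)\times\GL(3)$, with a cohomological application},
Int. Math. Res. Not. (2004).

\bibitem{Scholten} J.~Scholten, \emph{A non-selfdual 4-dimensional Galois
representation}, arXiv:math/9905219.

\bibitem{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally
symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{Sco} L.~Scott, \emph{Matrices and cohomology}, Ann. of Math. 105
(1977).

\bibitem{SerGC} J.-P.~Serre, \emph{Galois cohomology}, Springer (1997).

\bibitem{SerMW} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem},
3rd ed., Vieweg (1997).

\bibitem{Sim} C.~Simpson, \emph{Products of matrices}, CMS Conf. Proc. 12
(1991).

\bibitem{Tho12} J.~Thorne, \emph{On the automorphy of $l$-adic Galois
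representations with small residual image}, with an appendix by R.~Guralnick,
F.~Herzig, R.~Taylor and J.~Thorne, J. Inst. Math. Jussieu 11 (2012).

\bibitem{Tho17} J.~Thorne, \emph{A 2-adic automorphy lifting theorem for
unitary groups over CM fields}, Math. Z. 285 (2017).

\bibitem{Var} I.~Varma, \emph{Local-global compatibility for regular algebraic
cuspidal automorphic representations when $\ell\neq p$}, Forum Math. Sigma 12
(2024).

\end{thebibliography}

\end{document}
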